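\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wfvd}{\textsc{Weighted $\F$ Vertex Deletion}}

\title{Approximation and Parameterized Algorithms for Vertex Deletion to
Circle, Permutation and Comparability Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph class $\F$, \wfvd{} asks for a lightest set of vertices whose removal puts a
given $n$-vertex graph in $\F$. Agrawal, Lokshtanov, Misra, Saurabh and Zehavi obtained
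polylogarithmic approximation ratios for several classes of tree-like graphs, among them the
chordal and the distance hereditary graphs. We give a method for a different kind of class,
one whose indecomposable members have a unique representation. Our results are the following.
\begin{itemize}
\item Weighted vertex deletion to \emph{circle graphs}, \emph{permutation graphs},
\emph{comparability graphs} and \emph{cocomparability graphs} can be approximated within
$\OO(\log^3 n)$ in deterministic polynomial time.
\item All four problems are fixed-parameter tractable in the number of deleted vertices. This
settles the open cases of permutation and comparability graphs. For circle graphs the
algorithm is non-uniform.
\end{itemize}
The main tool is a theorem valid in all graphs. It does for Cunningham's split decomposition
what low-diameter decomposition does for connected components.
\end{abstract}

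\section{Introduction}

Fix a class $\F$ of graphs that is \emph{hereditary}, that is, closed under induced
subgraphs. We study the following problem.

\medskip
\noindent\fbox{\begin{minipage}{.96\textwidth}
\wfvd\\
\textbf{Input:} A graph $G$ with weights $w:V(G)\to\mathbb{Q}_{\ge0}$.\\
\textbf{Task:} Among the sets $X\subseteq V(G)$ with $G-X\in\F$, find one of least weight.
\end{minipage}}
\medskip

\noindent
The problem is NP-hard for every non-trivial $\F$~\cite{LY80}, and it has a constant-factor
approximation if $\F$ has finitely many minimal forbidden induced subgraphs~\cite{LY93}. Which
other classes allow a good approximation is an old question. Agrawal et al.~\cite{ALMSZ}
obtained polylogarithmic ratios for minor-closed classes of bounded treewidth, for chordal
graphs and for distance hereditary graphs. Constant ratios have since been found for the first
of these~\cite{Wlo} and for the intersection of the other two~\cite{AKL}.

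The graphs in all these classes decompose completely along small separators, cliques or cuts
of rank one, and the algorithms depend on this. Several of the most studied graph classes have
no such decomposition. Circle graphs and permutation graphs have unbounded rankwidth, and
comparability graphs include bipartite expanders. To our knowledge, neither a polylogarithmic
approximation nor a fixed-parameter algorithm was known for deletion to any of them. We give
both.

\begin{theorem}\label{thm:approx}
Let $\F$ be the class of circle, permutation, comparability, cocomparability or parity graphs.
Then \wfvd{} has a deterministic polynomial-time $\OO(\log^3 n)$-approximation algorithm.
\end{theorem}

\begin{theorem}\label{thm:fpt}
Let $\F$ be the class of circle, permutation, comparability or cocomparability graphs. In time
$f(k)\cdot n^{\OO(1)}$ one can find a set $X$ of at most $k$ vertices with $G-X\in\F$, or
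conclude that there is none. For the last three classes the algorithm is uniform and $f$ is
computable. For circle graphs it needs as advice a finite list of graphs that depends only
on~$k$.
\end{theorem}

\paragraph{Our Methods.}
A graph is \emph{prime} if it has no non-trivial cut of rank at most one. A prime circle graph
has only one chord diagram, and the complement of a prime cocomparability graph has only one
transitive orientation, up to symmetry. So the relative position of two vertices can be read
from any prime induced subgraph that contains them and a fixed anchor. If all these readings
agree, they combine into a representation of the whole graph. Membership in $\F$ thus becomes
a local matter once every few vertices lie in a \emph{small} prime subgraph. We call classes
with this behaviour \emph{rigid} (Section~\ref{sec:rigid}), and prove both theorems for rigid
classes.

For approximation, ``small'' means short with respect to a fractional solution.
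Theorem~\ref{thm:decomp} shows that in any graph one can delete a cheap set of vertices so
that such short prime subgraphs exist wherever they are needed. For the parameterized
algorithm, ``small'' means that the subgraph can be drawn at random so that, outside a bounded
set, it is unlikely to meet the solution. If this is impossible we find a cut of bounded rank
and recurse. Both arguments turn a question about cuts of rank one into a reachability
question in a digraph (Lemma~\ref{lem:digraph}).

We borrow several ideas. The digraph extends Cunningham's test for a split across a given
edge~\cite{Cun} from an edge to a path. Region growing comes from multicut
algorithms~\cite{GVY}, and its two-sided form from Seymour~\cite{Sey}. Rounding inside the
ellipsoid method is as in~\cite{CFLP}. The outer recursion of the parameterized algorithm is
recursive understanding~\cite{KT,CCHPP}, with logical types used as in~\cite{LRSZ} and a basis
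halved as in~\cite{OS}.

\paragraph{Circle Graphs.}
Agrawal et al.~\cite{ALMSZ} point to classes defined by forbidden vertex-minors as a target,
and reach the ratio $\OO(\log^3n)$ for the graphs of rankwidth one. Circle graphs are defined
by three forbidden vertex-minors~\cite{Bou94}. They are to vertex-minors what planar graphs
are to minors: a vertex-minor-closed class has unbounded rankwidth exactly when it contains
all of them~\cite{GKMW}. Theorem~\ref{thm:approx} gives the same ratio for this class.

\paragraph{Permutation and Comparability Graphs.}
Vertex deletion is fixed-parameter tractable for chordal~\cite{Marx}, interval~\cite{CM} and
distance hereditary graphs~\cite{EGK}, and W[2]-hard for perfect and weakly chordal
graphs~\cite{HHJKV}. Permutation and comparability graphs are well-known open cases. Motivated
by them, Bo\.zyk et al.~\cite{BDKNO} gave a fixed-parameter algorithm and a $9$-approximation
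for \emph{bipartite} permutation graphs. This is the closest earlier work that we know.

For comparability graphs the ratio in Theorem~\ref{thm:approx} cannot be made constant. Take
an instance of \textsc{Min-UnCut}, subdivide each edge twice, and make the original vertices
very heavy. A triangle-free graph is a comparability graph exactly when it is bipartite, so
the two problems coincide on this instance. A recent preprint shows that \textsc{Min-UnCut} is
NP-hard to approximate within any constant~\cite{OAI}. Nothing below depends on that result.

\section{Preliminaries}

Graphs are finite and simple, and logarithms are to base two. For a function $x$ on vertices,
$x(U)=\sum_{v\in U}x(v)$. We identify a path with its vertex set when convenient. A
\emph{minimal non-member} of $\F$ is a graph outside $\F$ all of whose proper induced
subgraphs are in $\F$. A vertex is \emph{universal} if it is adjacent to all others.

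\paragraph{Splits and Links.}
Let $E(u,v)$ be $1$ if $uv$ is an edge and $0$ otherwise. For disjoint sets $A,B$, let
$\rk(A,B)$ be the rank over $\mathbb{F}_2$ of the matrix $(E(a,b))_{a\in A,b\in B}$. A
\emph{split} of a set $U\subseteq V(G)$ is a partition $(A,B)$ of $U$ with $\rk(A,B)\le1$.
Equivalently, the edges between $A$ and $B$, if any, form a complete bipartite graph. The
split is \emph{non-trivial} if $|A|,|B|\ge2$. The set $U$ and the graph $G[U]$ are
\emph{prime} if $|U|\ge5$ and $U$ has no non-trivial split. Prime graphs are connected.

An \emph{anchor} is an induced path $K=(k_1,k_2,k_3,k_4)$. Every prime graph has one, since a
graph without one has a pair of twins, and this pair is a side of a split.

Let $S,T$ be disjoint. A set $U\supseteq S\cup T$ \emph{links} $S$ and $T$ if no split $(A,B)$
of $U$ has $S\subseteq A$ and $T\subseteq B$. We then call $U$ a \emph{link}. A superset of a
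link is a link, and a prime set links any two disjoint pairs of its vertices.

A \emph{module} is a set $M$ such that each vertex outside $M$ is adjacent to all or none of
$M$. It is \emph{non-trivial} if $2\le|M|<|V(G)|$.

\paragraph{The Classes.}
A word in which each vertex of $G$ occurs twice \emph{represents} $G$ if two vertices are
adjacent exactly when their occurrences alternate. The graphs with such a word are the
\emph{circle graphs}. A \emph{comparability graph} is a graph with a transitive orientation,
and a \emph{cocomparability graph} is the complement of one. The \emph{permutation graphs} are
the graphs that are both. In a \emph{parity graph}, any two induced paths with the same ends
have lengths of the same parity. All these classes are hereditary and recognizable in
polynomial time~\cite{Gol,GSH,CD}. We use the following known facts.

\begin{proposition}[\cite{Bou87,GSH}]\label{prop:circle}
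Every minimal non-circle graph is prime. The word representing a prime circle graph is unique
up to rotation and reversal.
\end{proposition}

\begin{proposition}[\cite{Gal,Gol}]\label{prop:comp}
\begin{enumerate}
\item[(a)] A minimal non-member of the comparability, cocomparability or permutation graphs
has at least five vertices and no non-trivial module.
\item[(b)] A comparability graph with no non-trivial module has only one transitive
orientation up to reversal.
\item[(c)] Up to complementation, every minimal non-comparability graph becomes a path or a
cycle after a bounded number of vertices are deleted.
\item[(d)] A graph is a permutation graph if and only if adding a universal vertex to it gives
a circle graph.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{CD}]\label{prop:parity}
A graph is a parity graph if and only if all its prime induced subgraphs are bipartite.
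\end{proposition}

\section{Rigid Classes}\label{sec:rigid}

\subsection{Two Lemmas on Links}

The first lemma obtains prime sets from links.

\begin{lemma}\label{lem:prime}
Suppose that $S$ contains an anchor, $G[S]$ has no isolated vertex, and $U$ links every two
disjoint pairs of $S$. Then there is a prime set $U'$ with $S\subseteq U'\subseteq U$.
\end{lemma}

\begin{proof}
Let $U'\subseteq U$ be minimal among the sets that link every two disjoint pairs of $S$.
Suppose that $U'$ has a non-trivial split $(A,B)$. One side, say $A$, contains at most one
vertex of $S$, and such a vertex has a neighbor in $B$.

If $\rk(A,B)=0$, then $S\subseteq B$. Every split of $B$ extends to a split of $U'$ by adding
$A$ to either side. Hence $B$ links all the pairs, contrary to minimality.

If $\rk(A,B)=1$, choose $a\in A$ with a neighbor in $B$, taking the vertex of $A\cap S$ if
there is one. Each vertex of $A$ has either no neighbor in $B$ or the same neighbors in $B$ as
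$a$. So every split of $B\cup\{a\}$ extends to a split of $U'$ by adding $A$ to the side of
$a$. This again contradicts minimality.

Finally $|U'|\ge5$, because an anchor has a non-trivial split.
\end{proof}

The second lemma is how we find links, and how we find splits when there is no good link.

\begin{lemma}\label{lem:digraph}
Let $P=(p_1,\dots,p_\ell)$, $\ell\ge2$, be an induced path in $G$. In polynomial time one can
construct a digraph $\Delta_P$ on $V(G)$ with the following property. For every $U\supseteq P$,
a partition $(A,B)$ of $U$ with $p_1\in A$ and $p_\ell\in B$ is a split if and only if no arc
of $\Delta_P$ goes from $A$ to $B$.
\end{lemma}

\begin{proof}
For $v\notin P$, let $\alpha(v)$ and $\beta(v)$ be the least and the greatest index of a
neighbor of $v$ on $P$. If there is none, put $\alpha(v)=\ell+1$ and $\beta(v)=0$. The arcs
are:
\begin{enumerate}
\item[(1)] $p_{j+1}\to p_j$ for $1\le j<\ell$;
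\item[(2)] $v\to p_{\beta(v)-1}$ for $v\notin P$ with $\beta(v)\ge2$;
\item[(3)] $p_{\alpha(v)+1}\to v$ for $v\notin P$ with $\alpha(v)<\ell$;
\item[(4)] $u\to v$ for distinct $u,v\notin P$ such that exactly one of the statements
``$uv$ is an edge'' and ``$\beta(u)=\alpha(v)+1$'' is true.
\end{enumerate}
An odd number of edges of $P$ go between $A$ and $B$. If $(A,B)$ is a split, they form a
complete bipartite graph, so there are at most two of them, and hence exactly one. Thus
$A\cap P$ is a prefix of $P$. Being a prefix is also equivalent to the absence of arcs of
type~(1) from $A$ to $B$. So we may assume that $A\cap P=\{p_1,\dots,p_i\}$.

Since $E(p_i,p_{i+1})=1$, the partition is a split if and only if
\begin{equation}\label{eq:rankone}
E(u,v)=E(u,p_{i+1})\,E(p_i,v)\qquad\text{for all }u\in A,\ v\in B .
\end{equation}
For $u,v\in P$ this holds because $P$ is induced. For $u\in A\setminus P$, it holds for all
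$v\in B\cap P$ exactly when $\beta(u)\le i+1$. For $v\in B\setminus P$, it holds for all
$u\in A\cap P$ exactly when $\alpha(v)\ge i$. These conditions say that no arc of type~(2)
or~(3) goes from $A$ to $B$.

Assume them, and let $u\in A\setminus P$ and $v\in B\setminus P$. Then
$\beta(u)\le i+1\le\alpha(v)+1$. The right side of~\eqref{eq:rankone} is $1$ exactly when both
inequalities are tight, that is, when $\beta(u)=\alpha(v)+1$. So~\eqref{eq:rankone} fails for
$u,v$ exactly when $u\to v$ is an arc of type~(4).
\end{proof}

In particular, let $P$ run from $S$ to $T$, and let $R$ be a directed path from $S$ to $T$ in
$\Delta_P$. Then $S\cup T\cup P\cup R$ links $S$ and $T$.

\subsection{Definition and Examples}

With each class we fix an operation $G\mapsto G^\circ$, which is either the identity or the
addition of a universal vertex. An \emph{obstruction} is a graph $O^\circ$, where $O$ is a
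minimal non-member of the class.

\begin{definition}
Let $\F$ be hereditary, recognizable in polynomial time, and closed under $G\mapsto G^\circ$.
We call $\F$ \emph{rigid} if one can assign to every prime $H\in\F$ and every anchor $K$ of
$H$ a function $\varphi_{H,K}$ on $V(H)^2$ so that the following hold.
\begin{enumerate}
\item[(R1)] Every obstruction is prime.
\item[(R2)] If $G\in\F$ and two prime sets $U,U'\subseteq V(G)$ contain an anchor $K$, then
$\varphi_{G[U],K}$ and $\varphi_{G[U'],K}$ agree on $(U\cap U')^2$.
\item[(R3)] Let $G$ be any graph, let $W\subseteq V(G)$ induce an obstruction, and let $K$ be
an anchor in $W$. Then no function $\varphi$ on $W^2$ has the following property: every
three-element set $I\subseteq W$ lies in a prime set $U\supseteq K$ such that $G[U]\in\F$ and
$\varphi$ agrees with $\varphi_{G[U],K}$ on $I^2$.
\end{enumerate}
\end{definition}

The functions $\varphi_{H,K}$ appear only in the analysis. The algorithms just test membership
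in $\F$.

\begin{lemma}\label{lem:examples}
The circle, permutation, cocomparability and parity graphs are rigid classes.
\end{lemma}

\begin{proof}
\emph{Circle graphs.} Let $G^\circ=G$. Then (R1) is in Proposition~\ref{prop:circle}. Take a
word representing a graph with an anchor $K$. It can be read cyclically in $16$ ways that
start at an occurrence of a letter of $K$: there are eight starting points and two directions.

We claim that the $16$ readings have distinct restrictions to $K$. Place the eight occurrences
at the corners of a regular octagon. If two restrictions coincide, a non-identity symmetry of
the octagon maps each of the four chords to itself. If it is a rotation, all chords are
diameters and $K$ is a clique. If it is a reflection, all chords but at most one are
perpendicular to the axis, and $K$ has three pairwise non-adjacent vertices. Both are
impossible.

Call a word \emph{normal} if it is the reading whose restriction to $K$ is lexicographically
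least, where $k_1<k_2<k_3<k_4$. The restriction of a normal word to a superset of $K$ is
normal. By Proposition~\ref{prop:circle}, a prime circle graph $H$ has exactly one normal
word. Let $\varphi_{H,K}(u,v)$ record, for all $i,j\in\{1,2\}$, whether the $i$th occurrence
of $u$ precedes the $j$th occurrence of $v$ in it.

For (R2), restrict a normal word of $G$ to $U$ and to $U'$. For (R3), a function $\varphi$
with the stated property defines a binary relation on $W\times\{1,2\}$. On $I\times\{1,2\}$,
for each triple $I$, this relation is a linear order that represents $G[I]$. So it is a linear
order that represents $G[W]$, which is a contradiction.

\emph{Permutation graphs.} Let $G^\circ$ be $G$ with a new universal vertex $z$. The class is
closed under this operation. Let $O$ be a minimal non-member, and let $(A,B)$ be a non-trivial
split of $O^\circ$ with $z\in B$. The column of $z$ is all ones, so $A$ is a non-trivial
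module of $O$. This contradicts Proposition~\ref{prop:comp}(a) and proves (R1). We use the
same functions as for circle graphs, so (R2) holds. A function as in (R3) would make $O^\circ$
a circle graph, contrary to Proposition~\ref{prop:comp}(d).

\emph{Cocomparability graphs.} The operation $G^\circ$ and the proof of (R1) are as for
permutation graphs. Let $H$ be a prime cocomparability graph. It has no module $M$ with
$2\le|M|\le|V(H)|-2$, and it is connected. So either $H$ has no non-trivial module, or it has
a universal vertex whose deletion leaves a graph with no non-trivial module. A universal
vertex is isolated in the complement. Hence, by Proposition~\ref{prop:comp}(b), the complement
of $H$ has exactly one transitive orientation with the arc $k_1\to k_3$. Let
$\varphi_{H,K}(u,v)$ record whether $u\to v$ is an arc of it. For (R2), restrict such an
orientation of the complement of $G$. (R3) holds because transitivity is a condition on
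triples.

\emph{Parity graphs.} Let $G^\circ=G$, and let $\varphi_{H,K}(u,v)$ be the parity of the
distance from $k_1$ to $u$ in $H$. Proposition~\ref{prop:parity} gives (R1), and the
definition of parity graphs gives (R2). Prime members are bipartite, so a function as in (R3)
would give a proper $2$-coloring of an obstruction. But bipartite graphs are parity graphs.
\end{proof}

Deletion to comparability graphs is deletion to cocomparability graphs in the complement, so
we do not treat it separately.

\subsection{The Local Test}

Let $\F$ be rigid and let $W\subseteq V(G)$ induce an obstruction. Fix an anchor $K$ in $W$.
For each three-element set $I\subseteq W$, let $S_I$ consist of $K$, $I$, and one neighbor in
$W$ of each vertex of $I$. Then $G[S_I]$ has no isolated vertex and $4\le|S_I|\le10$. So there
are at most $3\binom{10}{4}=630$ ways to choose two disjoint pairs of $S_I$.

\begin{lemma}\label{lem:test}
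For each $I$, let $U_I$ be a random subset of $V(G)$ that always links every two disjoint
pairs of $S_I$. Then there are $I$ and $I'$, possibly equal, such that independent samples $U$
of $U_I$ and $U'$ of $U_{I'}$ satisfy
\[\Pr\bigl[G[U\cup U']\in\F\bigr]\le 3/4 .\]
\end{lemma}

\begin{proof}
Suppose not. For each outcome $U$ of $U_I$ with $G[U]\in\F$, use Lemma~\ref{lem:prime} to fix
a prime set $\widehat U$ with $S_I\subseteq\widehat U\subseteq U$. Call the restriction of
$\varphi_{G[\widehat U],K}$ to $I^2$ the \emph{vote} of $U$. If $G[U\cup U']\in\F$, then $U$
and $U'$ both have votes, and by (R2) the votes agree on $(I\cap I')^2$.

Taking $I'=I$, two independent samples of $U_I$ have equal votes with probability more than
$3/4$. So a single vote $\lambda_I$ has probability more than $3/4$.

For arbitrary $I,I'$, the samples vote $\lambda_I$ and $\lambda_{I'}$ with probability more
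than $9/16$. As $9/16+3/4>1$, this can happen together with $G[U\cup U']\in\F$. Hence
$\lambda_I$ and $\lambda_{I'}$ agree on $(I\cap I')^2$. The functions $\lambda_I$ therefore
combine into one function on $W^2$, which contradicts (R3).
\end{proof}

\section{Approximation Algorithm}\label{sec:approx}

We now prove Theorem~\ref{thm:approx}. Most of the work lies in the following statement, which
does not involve $\F$. Given weights $w\ge0$ and lengths $x\ge0$ on the vertices, we put
$\vol(G)=\sum_v w(v)x(v)$.

\begin{theorem}\label{thm:decomp}
Given an $n$-vertex graph $G$, $w$ and $x$, one can compute in polynomial time a set $Z$ of
vertices of positive length, and a family $\mathcal{Q}$ of subsets of $V(G)$, such that:
\begin{enumerate}
\item[(i)] $w(Z)=\OO(\log^3n)\cdot\vol(G)$;
\item[(ii)] for each $Q\in\mathcal{Q}$, any two disjoint pairs of $Q$ have a link $U$ with
$x(U)\le5$;
\item[(iii)] every prime induced subgraph of $G-Z$ is isomorphic to an induced subgraph of
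$G[Q]$ for some $Q\in\mathcal{Q}$.
\end{enumerate}
The links in (ii) and the isomorphisms in (iii) can be found in polynomial time.
\end{theorem}

The sets in $\mathcal{Q}$ may meet $Z$. Throughout this section $n\ge5$,
$h=\lceil2\log(2n)\rceil$ and $\delta=1/(2h)$.

\subsection{One Level of the Decomposition}

Let $H$ be a graph and $Z\subseteq V(H)$. A partition of $V(H)\setminus Z$ is \emph{good} if
each part $C$ has at most $|V(H)|/2$ vertices and is a side of a split of $V(H)\setminus Z$.
The \emph{frontier} $\partial C$ is the set of vertices of $C$ with a neighbor outside
$C\cup Z$. All of them have the same neighbors outside $C\cup Z$.

A part is \emph{active} if its frontier is non-empty. Its \emph{representative} is then a
vertex of least length in the frontier. Let $Q$ be the set of representatives. Two vertices
in different parts are adjacent if and only if both are in frontiers and their representatives
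are adjacent.

\begin{lemma}\label{lem:level}
Let $H$ have between $5$ and $n$ vertices, each of length at most $\delta$. In polynomial time
one can find a set $Z$ of vertices of positive length and a good partition of
$V(H)\setminus Z$ such that
\[w(Z)\le8h\log(2n)\vol(H),\]
together with a link of length at most $4+4\delta$ for every two disjoint pairs of
representatives.
\end{lemma}

\begin{proof}
Start with $Z=\emptyset$ and the partition into singletons. Give each vertex $v$ the
\emph{mass} $w(v)x(v)+\vol(H)/n$. The total mass is at most $2\vol(H)$. For a representative
$v$ of a part $C$, let $\mu(v)$ be the mass of $C$ and let $\bar w(v)=w(\partial C)$. By the
choice of representatives,
\begin{equation}\label{eq:mass}
\bar w(v)x(v)\le\mu(v).
\end{equation}

\medskip\noindent\textbf{Searching for a Link.}
Let $S,T$ be disjoint pairs of $Q$. We work in $H[Q]$ and try up to two choices of a digraph
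$\Delta$ and a \emph{protected} set $\Pi$. The length of a path is measured by $x'$, which is
$0$ on $\Pi$ and equals $x$ elsewhere.

First let $\Delta$ be $H[Q]$ with each edge directed both ways, and let $\Pi=S\cup T$. If there
is a path from $S$ to $T$ of length at most $2$, take an induced one, $P$, and pass to
$\Delta=\Delta_P$ and $\Pi=S\cup T\cup P$. If there is again a path $R$ from $S$ to $T$ of
length at most $2$, then $S\cup T\cup P\cup R$ is a link of $x$-length at most $4+4\delta$.
When this succeeds for all $S,T$, we stop.

Otherwise we have $S,T,\Delta,\Pi$ such that the distance from $S$ to $T$ exceeds $2$. For
either choice, the second by Lemma~\ref{lem:digraph}, the following holds.
\begin{quote}
$(*)$ If $(A,Y,B)$ partitions $Q$ with $S\subseteq A$, $T\subseteq B$, $Y\cap\Pi=\emptyset$,
and no arc goes from $A$ to $B$, then $\rk(A,B)\le1$.
\end{quote}

\medskip\noindent\textbf{Growing a Region.}
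Let $d(v)$ be the least length of a path from $S$ to $v$, including $v$. The set
$\{v:d(v)\le1\}$ is disjoint from the set of vertices that have a path of length at most $1$
to $T$. So the parts represented by one of these two sets have at most $|V(H)|/2$ vertices in
total. We assume that it is the first; otherwise reverse all arcs and exchange $S$ and $T$.
For $0\le\theta\le1$ put
\[A_\theta=\{v:d(v)\le\theta\},\qquad Y_\theta=\{v:d(v)-x'(v)\le\theta<d(v)\},\]
and let $B_\theta$ be the rest of $Q$. The vertices of $Y_\theta$ have $x'>0$, and the
partition $(A_\theta,Y_\theta,B_\theta)$ meets the hypotheses of $(*)$.

For $A\subseteq Q$ let $g(A)=\mu(A)-\max_{v\in A}\mu(v)$. This function is monotone. We claim
that some $\theta$ satisfies
\begin{equation}\label{eq:cut}
\bar w(Y_\theta)\le4h\,g(A_\theta).
\end{equation}
If $\vol(H)=0$, the left side is zero by~\eqref{eq:mass}. Otherwise consider the sets
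$A^j=A_{j/h}$ for $0\le j\le h$. They contain the pair $S$, so $\mu(A^j)$ and $g(A^j)$ lie
between $\vol(H)/n$ and $2\vol(H)$. Each of the two sequences therefore more than doubles in
fewer than $\log(2n)$ steps. Hence there is $j<h$ with
\[\mu(A^{j+1})\le2\mu(A^j)\qquad\text{and}\qquad g(A^{j+1})\le2g(A^j).\]
Let $L=A^{j+1}\setminus A^j$, and let $a$ maximize $\mu$ in $A^{j+1}$. If $a\in A^j$, then
$\mu(L)=g(A^{j+1})-g(A^j)\le g(A^j)$. If $a\notin A^j$, then
$\mu(L)\le\mu(A^j)\le g(A^{j+1})\le2g(A^j)$.

For $\theta\in[j/h,\,j/h+\delta]$ we have $Y_\theta\subseteq L$, as lengths are at most
$\delta$. For uniform $\theta$ in this interval, $v\in Y_\theta$ with probability at most
$x(v)/\delta$. By~\eqref{eq:mass}, the expectation of $\bar w(Y_\theta)$ is at most
$2h\mu(L)\le4h\,g(A^j)$. Since $g(A^j)\le g(A_\theta)$, the claim follows. There are only
$\OO(n)$ distinct partitions $(A_\theta,Y_\theta,B_\theta)$, so we can find such a $\theta$.

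\medskip\noindent\textbf{Update.}
Move the frontiers of the parts represented in $Y_\theta$ to $Z$. They have weight
$\bar w(Y_\theta)$, and all their vertices have positive length. What remains of each of these
parts, if anything, is an inactive part.

Then merge the parts represented in $A_\theta$. The adjacency matrix between the merged part
and the rest of $H-Z$ arises from the matrix between $A_\theta$ and $B_\theta$ by repeating
rows and columns and adding zero rows and columns. So the partition is still good. We
recompute frontiers and representatives and repeat. Since $|A_\theta|\ge2$, the number of
active parts drops each time.

\medskip\noindent\textbf{Cost.}
The value $g(A_\theta)$ is the mass of all the merged parts except a heaviest one. Whenever a
vertex contributes to it, the mass of the part containing that vertex at least doubles. A part
loses vertices only when it becomes inactive, and inactive parts are never merged. So a vertex
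contributes at most $\log(2n)$ times. Summing~\eqref{eq:cut} gives
$w(Z)\le4h\cdot\log(2n)\cdot2\vol(H)$.
\end{proof}

\subsection{General Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
First put all vertices of length more than $\delta$ into $Z$. They have weight at most
$2h\vol(G)$. Apply the following procedure to the remaining graph.

\medskip\noindent\textbf{Recursion.}
A call receives an induced subgraph $H$ of $G$ in which some lengths have been reset to zero.
If $H$ has at most four vertices, it does nothing. Otherwise it applies Lemma~\ref{lem:level},
which gives a set $Z_H$ and a good partition. It adds $Z_H$ to $Z$ and the set of
representatives to $\mathcal{Q}$.

For each part $C$ it then recurses on a graph $H_C$. If $C$ is inactive, $H_C=H[C]$. If $C$ is
active, $H_C=H[C\cup\{b_C\}]$, where $b_C$ is any vertex outside $C\cup Z_H$ with a neighbor
in $C$. The length of $b_C$ is reset to zero in this call, so neither the call nor its
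descendants delete it.

\medskip\noindent\textbf{Cost and Running Time.}
We have $|V(H_C)|-2\le(|V(H)|-2)/2$, so there are at most $\log n$ levels of non-trivial
calls. The numbers $|V(H_C)|-2$ of the non-trivial children of a call sum to at most
$|V(H)|-2$, so each level has at most $n$ such calls. Also $\sum_C\vol(H_C)\le\vol(H)$. Thus
each level costs at most $8h\log(2n)\vol(G)$, which gives~(i).

In any call, at most $\log n$ lengths have been reset. So the links have original length at
most $4+(4+\log n)\delta\le5$, which gives~(ii).

\medskip\noindent\textbf{Prime Subgraphs.}
We prove by induction that if a prime set $W\subseteq V(H)$ avoids the vertices deleted by the
call on $H$ and its descendants, then some member of $\mathcal{Q}$ contains an induced copy of
$H[W]$.

Suppose that $W$ has at most one vertex in each part. As $H[W]$ is connected, these vertices
lie in frontiers. Replacing them by their representatives gives the copy.

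Otherwise $|W\cap C|\ge2$ for some part $C$. Since $W$ is prime, $|W\setminus C|\le1$. A vertex
of $W\setminus C$ has a neighbor in $C$, so its neighborhood in $C$ is $\partial C$. The same
is true of $b_C$. Replacing that vertex, if it exists, by $b_C$ gives a copy of $H[W]$ in
$H_C$, and the induction hypothesis applies to it.
\end{proof}

\subsection{Rounding}

By Lemma~\ref{lem:examples}, the next theorem implies Theorem~\ref{thm:approx}.

\begin{theorem}\label{thm:rigidapprox}
For every rigid class $\F$, \wfvd{} has a deterministic polynomial-time
$\OO(\log^3n)$-approximation algorithm.
\end{theorem}

\begin{proof}
The indicator vector of any solution satisfies
\begin{equation}\label{eq:lp}
x(U)\ge1\qquad\text{for all }U\subseteq V(G)\text{ with }G[U]\notin\F .
\end{equation}
Given $x\in[0,1]^{V(G)}$, we find either a violated constraint or a solution of weight
$\OO(\log^3n)\sum_vw(v)x(v)$.

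Apply Theorem~\ref{thm:decomp} to $G^\circ$ with lengths $6301x$. The added vertex, if any,
gets length and weight zero, so it is not in $Z$. If $G-Z\in\F$, return $Z$. Otherwise find a
minimal non-member $O$ in $G-Z$ by deleting vertices one at a time. The obstruction $O^\circ$
is a prime induced subgraph of $G^\circ-Z$. So we can find a set $W$, contained in some
$Q\in\mathcal{Q}$, that induces a copy of it.

For each triple $I\subseteq W$, let $U_I$ be the union of the at most $630$ links given
by~(ii) for the pairs of $S_I$. Apply Lemma~\ref{lem:test} in $G^\circ$ to these deterministic
sets. It gives $I,I'$ such that $U=U_I\cup U_{I'}$ does not induce a member of $\F$, and we
find them by trying all choices. As $\F$ is hereditary and closed under $G\mapsto G^\circ$, we
have $G[U\cap V(G)]\notin\F$. But $x(U)\le2\cdot630\cdot5/6301<1$, so this set
violates~\eqref{eq:lp}.

We may assume that all weights are positive and that $G\notin\F$. For a bound $\Lambda$, run
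the ellipsoid method~\cite{GLS} on the polytope of all $x\in[0,1]^{V(G)}$ that
satisfy~\eqref{eq:lp} and $\sum_vw(v)x(v)\le\Lambda$. Use the procedure above to
separate~\eqref{eq:lp}. In polynomial time, either the procedure returns a solution of weight
$\OO(\log^3n)\Lambda$, or we learn that the polytope is empty. In the latter case $\Lambda$ is
less than the optimum $\opt$. Start with the least vertex weight and keep doubling $\Lambda$.
We obtain a solution for some $\Lambda\le2\opt$.
\end{proof}

The proof also bounds the integrality gap of~\eqref{eq:lp} by $\OO(\log^3n)$.

\section{Parameterized Algorithm}\label{sec:fpt}

We turn to Theorem~\ref{thm:fpt}. Let $\F$ be rigid, let $k\ge1$, and put $m=11000k$. Each
graph now comes with a set $D$ of \emph{deletable} vertices. A \emph{solution} for $H$ is a
set $X\subseteq D$ with $|X|\le k$ and $H-X\in\F$. A \emph{$(p,q)$-cut} of $H$ is a partition
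$(A,Y,B)$ of $V(H)$ with
\[\rk(A,B)\le1,\qquad |Y|<p,\qquad |A\cap D|>q,\qquad |B\cap D|>q .\]
We first give an algorithm that solves the problem unless it meets such a cut. We then use the
cuts to shrink $D$.

\subsection{Branching or Cutting}

\begin{lemma}\label{lem:menger}
Let $\Delta$ be a digraph on $V(H)$ with a path from $S$ to $T$, where $S\cap T=\emptyset$,
and let $\Pi\supseteq S\cup T$. In polynomial time one can find one of the following.
\begin{enumerate}
\item[(a)] A partition $(A,Y,B)$ with $S\subseteq A$, $T\subseteq B$, $Y\cap\Pi=\emptyset$,
$|Y|<m$, no arc from $A$ to $B$, and more than $q$ deletable vertices in each of $A$ and $B$.
\item[(b)] A set $C\subseteq D$ with $|C|\le2q+2$, and $m$ paths from $S$ to $T$, not
necessarily distinct, such that each vertex of $D\setminus(C\cup\Pi)$ is on at most one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a path $R$ from $S$ to $T$. Let $C$ consist of its first $q+1$ and its last $q+1$
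deletable vertices, or of all its deletable vertices if there are fewer than $2q+2$. Give
capacity $1$ to the vertices of $D\setminus(C\cup\Pi)$ and infinite capacity to all others. An
integral flow of value $m$ from $S$ to $T$ gives~(b).

If there is none, some $Y\subseteq D\setminus(C\cup\Pi)$ with $|Y|<m$ meets all paths from $S$
to $T$. It meets $R$, and only between the two groups that form $C$. Let $A$ be the set
reachable from $S$ in $\Delta-Y$, and let $B$ be the rest of $\Delta-Y$. The first group lies
in $A$ and the second in $B$, so~(a) holds.
\end{proof}

\begin{lemma}\label{lem:spread}
Suppose that $V(H)$ links the disjoint pairs $S$ and $T$. In polynomial time one can find
either an $(m,q)$-cut of $H$, or a set $C\subseteq D$ with $|C|\le4+(m+1)(2q+2)$ and a list of
$m^2$ links of $S$ and $T$ such that each vertex of $D\setminus C$ is in at most $2m$ of them.
\end{lemma}

\begin{proof}
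There is a path from $S$ to $T$ in $H$, or else a split of rank zero would separate them.
Apply Lemma~\ref{lem:menger} to $H$, with each edge directed both ways, and to $\Pi=S\cup T$.
Outcome~(a) is an $(m,q)$-cut. In outcome~(b), shorten the paths to induced paths
$P_1,\dots,P_m$.

By Lemma~\ref{lem:digraph}, each $\Delta_{P_i}$ has a path from $S$ to $T$. Apply
Lemma~\ref{lem:menger} to it with $\Pi=S\cup T\cup P_i$. Outcome~(a) is an $(m,q)$-cut, again
by Lemma~\ref{lem:digraph}. Otherwise we get paths $R_{i1},\dots,R_{im}$.

Return the links $S\cup T\cup P_i\cup R_{ij}$. Let $C$ be the union of $(S\cup T)\cap D$ and
the $m+1$ sets obtained. A vertex of $D\setminus C$ lies on at most one $P_i$, which accounts
for $m$ links. For every other $i$ it lies on at most one $R_{ij}$.
\end{proof}

\begin{lemma}\label{lem:branch}
Given $H\notin\F$ and $q\ge1$, one can find in time $(k|V(H)|)^{\OO(1)}$ either an $(m,q)$-cut
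of $H$, or a set of $\OO(kq)$ deletable vertices that meets every solution for $H$.
\end{lemma}

\begin{proof}
We work in $H^\circ$, where the added vertex, if any, is not deletable. Find a set $W$ that
induces an obstruction. It is prime, so $V(H^\circ)$ links any two disjoint pairs of $W$.
Apply Lemma~\ref{lem:spread} to each two such pairs. An $(m,q)$-cut of $H^\circ$ restricts to
one of $H$, so assume that none is found.

For a triple $I\subseteq W$, let $C_I$ be the union of the at most $630$ sets $C$ obtained for
the pairs of $S_I$. To sample $U_I$, choose $t\in\{1,\dots,m^2\}$ uniformly and take the union
of the $t$th links of the corresponding lists. A vertex of $D\setminus C_I$ lies in $U_I$ with
probability at most $1260/m$. Find $I,I'$ as in Lemma~\ref{lem:test} by testing all outcomes,
and return $C_I\cup C_{I'}$.

Suppose that a solution $X$ avoids this set. Then $X$ meets the union of the two samples with
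probability at most $2520k/m<1/4$. When it does not, that union induces a subgraph of
$(H-X)^\circ\in\F$. This contradicts the choice of $I,I'$.
\end{proof}

\begin{lemma}\label{lem:solve}
Let $H_1,\dots,H_t$ be graphs with the same set $D$ of deletable vertices. In time
$(2kq)^{\OO(k)}$ times a polynomial in the input size, one can find a smallest common
solution, or report that there is none, or find an $(m+k,q)$-cut of some $H_j$.
\end{lemma}

\begin{proof}
Build a search tree whose nodes are sets $X'\subseteq D$, starting with $\emptyset$. Suppose
that $|X'|<k$ and $H_j-X'\notin\F$ for some $j$. Apply Lemma~\ref{lem:branch} to $H_j-X'$. If
it returns a cut, add $X'$ to the middle set and stop. Otherwise branch on adding one vertex
of the returned set to $X'$.

Let $X$ be a smallest common solution. Every node $X'\subsetneq X$ has a child contained in
$X$. So if no cut is found, $X$ is a node of the tree.
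\end{proof}

\subsection{General Graphs}

An \emph{$s$-colored graph} is a graph, possibly empty, in which each vertex has a color from
$\mathbb{F}_2^s$. For two such graphs, $H\oplus\Gamma$ is their disjoint union together with
all edges between a vertex of $H$ and a vertex of $\Gamma$ whose colors have inner product~$1$.

A finite set $\T_s$ of $s$-colored graphs is a \emph{test family} if for every $s$-colored
$\Gamma$ there is $J\subseteq\T_s$ such that each member of $J$ uses the same set of colors as
$\Gamma$, and for all $s$-colored $H$,
\[H\oplus\Gamma\in\F\iff H\oplus\Gamma'\in\F\text{ for all }\Gamma'\in J .\]
By CMSO$_1$ we mean monadic second-order logic with quantification over vertex sets and
modular counting.

\begin{lemma}\label{lem:tests}
If a hereditary class $\F$ is definable in {\rm CMSO}$_1$, then it has a test family $\T_s$
for every $s$. If in addition its minimal non-members have bounded cliquewidth, then $\T_s$
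can be computed from $s$.
\end{lemma}

\begin{proof}
Let $\F$ be defined by a sentence of quantifier rank $t\ge1$. The \emph{type} of a colored
graph is the set of sentences of quantifier rank at most $t$, with the same moduli, that it
satisfies. We use the standard composition theorem~\cite{CE}: there are finitely many types,
and the type of a disjoint union, or of the result of a quantifier-free redefinition of edges
and labels, can be computed from the types of the arguments. So the type of $\Gamma$
determines which colors it uses and for which $H$ we have $H\oplus\Gamma\in\F$. Taking one
graph of each type gives a test family.

For the second claim, suppose that $H\oplus\Gamma\notin\F$. Take a minimal non-member in it.
Let $\Gamma_0$ be induced by the vertices of this non-member that lie in $\Gamma$, together
with one vertex of each color of $\Gamma$. Then $H\oplus\Gamma_0\notin\F$, and the cliquewidth
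of $\Gamma_0$ is at most a computable number $c_s$.

Let $\T_s$ contain one graph of each type that occurs among the $s$-colored graphs of
cliquewidth at most $c_s$. It is computed by applying the cliquewidth operations to labeled
graphs until no new type appears. Given $\Gamma$, let $J$ represent the types of those induced
subgraphs of $\Gamma$ that have cliquewidth at most $c_s$ and use all its colors. The previous
paragraph gives one direction of the required equivalence, and heredity gives the other.
\end{proof}

\begin{theorem}\label{thm:rigidfpt}
Let $\F$ be rigid and let $r=2(m+2k)$. Given test families $\T_0,\dots,\T_r$, one can find a
solution for $G$, or report that there is none, in time $f\cdot n^{\OO(1)}$. Here $f$ is
computable from $k$ and the test families.
\end{theorem}

\begin{proof}
Let $q=k\cdot\max_{s\le r}2^{|\T_s|}$ and $V=V(G)$. If $|D|\le q$, try all subsets of $D$.
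Otherwise we replace $D$ by a proper subset that still contains a solution if $D$ does, and
repeat.

\medskip\noindent\textbf{Recursion.}
A call receives a set $A\subseteq V$ with $|A\cap D|>q$ and $s=\rk(A,V\setminus A)\le r$. The
first call has $A=V$. Choose $b_1,\dots,b_s\in V\setminus A$ whose columns form a basis of the
column space of the adjacency matrix between $A$ and $V\setminus A$. Color each vertex of $A$
by its adjacencies to $b_1,\dots,b_s$. Color each other vertex by the coordinates of its
column in this basis. Then $G=G[A]\oplus G[V\setminus A]$, and the color of $b_i$ is the unit
vector $e_i$.

Consider each $J\subseteq\T_s$ in which every member uses at least $s-k$ of the colors
$e_1,\dots,e_s$. Apply Lemma~\ref{lem:solve} to the graphs $G[A]\oplus\Gamma'$, $\Gamma'\in J$,
with deletable set $A\cap D$.

\medskip\noindent\textbf{Termination.}
Suppose that no cut is found. Let $X_J$ be the smallest common solution returned for $J$, when
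there is one. Replace $D$ by $(D\setminus A)\cup\bigcup_JX_J$. The sets $X_J$ have at most $q$
vertices in total, so $D$ shrinks.

To see that this is safe, let $X$ be a solution for $G$. Let $J$ be the subset of $\T_s$ that
corresponds to $\Gamma=G[V\setminus(A\cup X)]$. At most $k$ of the vertices $b_i$ are in $X$,
so $J$ was considered. The set $X\cap A$ is a common solution for $J$. Hence $X_J$ exists and
$|X_J|\le|X\cap A|$. By the choice of $J$ we have $(G[A]-X_J)\oplus\Gamma\in\F$. So
$(X\setminus A)\cup X_J$ is a solution within the new set $D$.

\medskip\noindent\textbf{Recursive Call.}
Otherwise we have an $(m+k,q)$-cut $(A_1,Y,A_2)$ of some $G[A]\oplus\Gamma'$. For each color
$e_i$ used by $\Gamma'$, select one vertex of that color. It has the same neighbors in $A$ as
$b_i$. By symmetry, assume that $A_1$ contains at most $s/2$ selected vertices. Put
$A'=A_1\cap A$. All deletable vertices of this instance are in $A$, so $|A'\cap D|>q$ and
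$A'\ne A$.

Consider the adjacency matrix between $A'$ and $V\setminus A'$. Its column space is spanned by
the columns of $A\setminus A'$ and of $b_1,\dots,b_s$. We divide these into four groups.
\begin{itemize}
\item The columns of $A\cap A_2$, and of those $b_i$ whose selected vertex is in $A_2$, span a
space of dimension at most $1$.
\item The columns of $A\cap Y$, and of those $b_i$ whose selected vertex is in $Y$, number at
most $m+k-1$.
\item At most $s/2$ of the $b_i$ have their selected vertex in $A_1$.
\item At most $k$ of the $b_i$ have no selected vertex.
\end{itemize}
Hence $\rk(A',V\setminus A')\le m+2k+r/2=r$, and we recurse on $A'$.

Each reduction of $D$ takes at most $n$ calls, and there are at most $n$ reductions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
The circle, permutation and cocomparability graphs are rigid by Lemma~\ref{lem:examples}.
Circle graphs are definable in CMSO$_1$, because they have three forbidden
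vertex-minors~\cite{Bou94} and containing a fixed vertex-minor is definable~\cite{CO}.
Comparability graphs are definable~\cite{Cou}, and therefore so are cocomparability and
permutation graphs. By Proposition~\ref{prop:comp}(c), the minimal non-members of these last
three classes have bounded cliquewidth. Apply Lemma~\ref{lem:tests} and
Theorem~\ref{thm:rigidfpt} with $D=V(G)$. For comparability graphs, complement the input.
\end{proof}

\section{Conclusion}

Unique representation of prime graphs is enough for a polylogarithmic approximation of vertex
deletion. Together with logical definability, it also gives fixed-parameter tractability. We
leave the following questions open.
\begin{itemize}
\item Is there a constant-factor approximation for deletion to permutation graphs or to circle
graphs? The reduction from \textsc{Min-UnCut} does not apply to them.
\item Can the three logarithms in Theorem~\ref{thm:decomp} be reduced to one?
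\item Can test families for circle graphs be computed? It would suffice to bound the
cliquewidth of the minimal non-circle graphs.
\item Do these problems have algorithms running in time $2^{\OO(k)}n^{\OO(1)}$, or polynomial
kernels?
\item Does every vertex-minor-closed class allow a polylogarithmic approximation?
\end{itemize}

\end{document}
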